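\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\eps{\varepsilon}
\def\dd{{\rm d}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\X{\mathcal{X}}
\def\de{\partial}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\Arg{{\rm Arg}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Generic loss of compactness for planar vorticity]{On generic loss of compactness for planar vorticity: the shear near a point vortex and at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that generic solutions of the 2D Euler equations on the plane, of any size and sign, do not have precompact orbits in the space of continuous vorticities with finite first moment, even modulo translations. Either the vorticity spreads to infinity, or it develops oscillations of fixed amplitude at scale $1/t$. For nonnegative vorticity with finite second moment, the second alternative holds on an open dense set of data. In the presence of a point vortex, equicontinuity is lost for an explicit open dense set of $C^1$ perturbations. No stability, smallness or symmetry is assumed.
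\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The linearized dynamics around a point vortex of strength $\kappa$ can be solved explicitly. In polar coordinates,
\begin{align}\label{eq:passive}
\omega(t,r,\theta)=\omega_0\Big(r,\theta-\frac{\kappa t}{2\pi r^2}\Big).
\end{align}
Unless $\omega_0$ is radial, it is wound into a spiral with spacing of order $1/t$, and the orbit loses compactness. This is the mechanism behind inviscid damping.

It is expected that such irreversible behavior is typical for the full Euler equations, far from any equilibrium. \v{S}ver\'ak conjectured that generic vorticity orbits are not precompact in $L^2$, and Yudovich that generic smooth solutions lose regularity in infinite time (see \cite{Sverak,MSY} and the survey \cite{DE}). The works closest to the present one are the following.
\begin{itemize}
\item Coti Zelati and Zillinger \cite{CZZ} proved linear inviscid damping for a class of circular flows that degenerate as $r\downarrow0$ and $r\uparrow\infty$, with the point vortex as the main example. Smooth monotone vortices are treated in \cite{BCZV}. Ionescu and Jia \cite{IJ} proved nonlinear axisymmetrization for small Gevrey perturbations of a point vortex, compactly supported away from it.
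\item Nadirashvili \cite{Nad} found wandering solutions in an annulus. Drivas, Elgindi and Jeong \cite{DEJ} proved that twisting of trajectories persists near stable steady states, and deduced filamentation and wandering there. These arguments use that the velocity stays close to a known flow for all times.
\item Following ideas of Shnirelman \cite{Shn}, Alazard and Said \cite{AS} showed that generic smooth solutions lose regularity in infinite time. Particular solutions with very fast gradient growth are constructed in \cite{KS,ChenZhang}. Growth of a given regularity norm does not by itself rule out precompactness in the uniform norm.
\end{itemize}

In this article we use the two degenerate regions of \cite{CZZ} to obtain nonlinear results for large data. Close to a point vortex, and far from any vorticity distribution with nonzero circulation, the angular velocity behaves like $r^{-2}$. The integral of $r^{-2}$ diverges logarithmically at both ends. We construct two Lyapunov functionals in which this logarithm beats the effect of the rest of the flow, about which we know almost nothing.

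As a result we prove the analogue of \v{S}ver\'ak's conjecture for continuous vorticity on the plane. To our knowledge, this is the first generic loss of compactness at the level of continuity that is not restricted to a neighborhood of a stable state. The conjecture in its original $L^2$ form remains open (see Remark \ref{rem:limits}).

\subsection{The Euler and vortex-wave equations}\label{sec:eq}
We identify $\R^2$ with $\C$. Given $\omega_0\in L^1\cap L^\infty$, we consider
\begin{align}\label{eq:Euler}
\omega(t,\Phi_t(a))=\omega_0(a),\qquad u(t,x)=\frac{i}{2\pi}\int\frac{\omega(t,y)}{\bar x-\bar y}\,\dd y,
\end{align}
where $\Phi_0$ is the identity and the flow $\Phi_t$ is defined in one of two ways.
\begin{enumerate}
\item For the Euler equations, $\de_t\Phi_t=u(t,\Phi_t)$. There is a unique global solution \cite{Yud}.
\item For the vortex-wave system, with a point vortex of strength $\kappa\neq0$ starting at $z_0$,
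\begin{align}\label{eq:vw}
\de_t\Phi_t=u(t,\Phi_t)+\frac{i\kappa}{2\pi(\bar\Phi_t-\bar z(t))},\qquad \dot z=u(t,z).
\end{align}
Global solutions exist \cite{MP,LM}. Our result applies to each of them, so uniqueness is not needed.
\end{enumerate}
In both cases $u$ is continuous, uniformly log-Lipschitz in space, and satisfies $\|u\|_{L^\infty}^2\le C\|\omega_0\|_{L^1}\|\omega_0\|_{L^\infty}$. The singular term in \eqref{eq:vw} is tangent to circles around $z(t)$. Hence, by Osgood's lemma, no other particle reaches the vortex, and we set $\Phi_t(z_0)=z(t)$. The maps $\Phi_t$ are then area-preserving homeomorphisms of $\C$, jointly continuous in time and space.

By the antisymmetry of the kernel, the quantities
\begin{align*}
\Gamma=\int\omega\,\dd x,\qquad \kappa z+\int x\,\omega\,\dd x,\qquad \kappa|z|^2+\int|x|^2\omega\,\dd x
\end{align*}
are conserved whenever the integrals converge absolutely. Here $\kappa=0$ for the Euler equations.

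\subsection{Main results}
Let $C_0$ denote the continuous functions vanishing at infinity. Our phase space is
\begin{align*}
\X=\Big\{\omega\in C_0:\ \|\omega\|_{\X}:=\|\omega\|_{L^\infty}+\int(1+|x|)|\omega|\,\dd x<\infty\Big\},
\end{align*}
which is preserved by the evolution. We measure small scales by
\begin{align*}
d_\eps[f]=\min\Big\{1,\ \inf\big\{|x-y|:\ |f(x)-f(y)|\ge\eps\big\}\Big\}.
\end{align*}
If a family of functions is precompact in $C_0$, possibly after translating each member, then $d_\eps$ is bounded away from zero on it for every $\eps>0$.

\begin{theorem}\label{thm:generic}
There is a dense $G_\delta$ set of data in $\X$ for which the solution of the Euler equations satisfies at least one of the following:
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\sup_{t\ge0}\ \inf_{c\in\C}\int|x-c|\,|\omega(t,x)|\,\dd x=\infty$;
\item there are $\eps,C>0$ such that $d_\eps[\omega(t)]\le C/t$ for all sufficiently large $t$.
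\end{enumerate}
In particular, the orbit $\{\omega(t)\}_{t\ge0}$ is not precompact in $\X$, even modulo translations. The same holds for a dense $G_\delta$ set of data in any Fr\'echet space that is continuously embedded in $\X$ and contains $C_c^\infty$ densely, such as the Schwartz class.
\end{theorem}

In case (ii) no modulus of continuity survives, and $\|\omega(t)\|_{C^\alpha}\ge ct^\alpha$ for all $\alpha\in(0,1]$. This is the rate of \eqref{eq:passive}. For vorticity of one sign the conclusion is unconditional and robust. Let $\X_+$ be the cone of nonnegative functions in $C_0$ with finite second moment, with the metric given by $\|\omega\|_{L^\infty}+\int(1+|x|^2)|\omega|\,\dd x$.

\begin{theorem}\label{thm:positive}
There is an open dense subset of $\X_+$ each point of which has a neighborhood $\mathcal V$ and constants $\eps,C,T_0>0$ with the following property. Every Euler solution starting in $\mathcal V$ satisfies
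\begin{align*}
d_\eps[\omega(t)]\le \frac Ct\quad\text{and}\quad\omega(t)\notin\mathcal V,\qquad\forall t\ge T_0.
\end{align*}
In particular, the non-wandering set of the Euler flow is nowhere dense in $\X_+$.
\end{theorem}

Near a point vortex we obtain an explicit condition on the data.

\begin{theorem}\label{thm:pv}
Let $\kappa\ne0$ and $\omega_0\in L^1\cap C_0$. Suppose that $z_0$ lies on a simple closed $C^1$ curve on which $\omega_0$ is constant, and near which $\omega_0$ is $C^1$ with nonvanishing gradient. Then every solution of the vortex-wave system satisfies
\begin{align*}
\inf_{t\ge0}d_\eps[\omega(t)]=0\qquad\text{for some }\eps>0.
\end{align*}
Thus its orbit is not precompact in $C_0$, even modulo translations. If moreover $\kappa\omega_0>0$ everywhere and $\omega_0$ has finite second moment, then $d_\eps[\omega(t)]\le C/t$ for some $\eps,C>0$ and all large $t$.
\end{theorem}

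The hypothesis holds whenever $\omega_0$ is $C^1$ and $\omega_0(z_0)$ is a nonzero regular value. This condition is open in $L^1\cap C^1_0$. It is also dense: approximate by a function in $C_c^\infty$ with nonzero gradient at $z_0$, apply Sard's theorem, and translate slightly.

\subsection{Eccentric islands}
An \emph{island} is a quadruple of nested sets
\begin{align*}
P\subset U\subset K\subset D,
\end{align*}
where $P,K$ are closed and $U,D$ are open bounded Jordan domains. Its \emph{ratio} is $|P|/(1+|D\setminus P|)$. We say that $\omega_0\in\X$ \emph{carries} the island at amplitude $\eps$ if the following conditions hold.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $|\omega_0|>2\eps$ on $\de P\cup\de K$, and $|\omega_0|<\eps$ on $\de U\cup\de D$.
\item\label{H2} $\int_{K\setminus U}|\omega_0|\,\dd x>\frac12\int|\omega_0|\,\dd x$.
\end{enumerate}
We make three comments on this definition.
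\begin{itemize}
\item One should picture $K$ as a large disc around the bulk of the vorticity, and $P$ as a C-shaped region that fills almost all of $K$ but avoids the bulk.
\item By \ref{H1}, the images of $\de P$ and $\de U$ stay at distance at least $d_\eps[\omega(t)]$, and so do those of $\de K$ and $\de D$.
\item Both conditions are open in $\X$, and $\eps$ may be arbitrarily small.
\end{itemize}
Theorems \ref{thm:generic} and \ref{thm:positive} follow from a quantitative statement.

\begin{theorem}\label{thm:island}
For every $M\ge1$ there is $\Lambda(M)\ge1$ with the following property. Let $\omega$ be an Euler solution such that $|\Gamma|\ge1/M$ and $\|\omega(t)\|_\X\le M$ for $t\in[0,T]$. If $\omega_0$ carries an island of ratio at least $\Lambda(M)$ at amplitude $\eps$, then
\begin{align*}
\min\big\{d_\eps[\omega_0],\,d_\eps[\omega(T)]\big\}\le\frac{C(M,\eps,|D|)}{T}.
\end{align*}
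\end{theorem}

The main difficulty is that particles are not known to remain in any fixed annulus. Even for nonnegative vorticity, the available bound allows the support to spread like $t^{1/4}$ \cite{ISG,CFW}. The island could therefore leave the region of strong shear, or be unwound by slow radial motions.

We exclude both possibilities with two functionals. The first shows that $P$ cannot occupy many dyadic annuli around the vortex unless it filaments. The second shows the same for the exterior of $D$. When the ratio is large, these two sets together fill many dyadic annuli.

Averages of winding numbers are a classical tool for area-preserving maps \cite{GG}, and were applied to the Euler equations in \cite{DEJ}. Our first functional is modeled on the monotonicity of linking for twist maps \cite{Ang}, which we use on a double cover of the punctured plane. The second is a truncated form of the symplectic action.

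\begin{remark}\label{rem:limits}
Our results do not give loss of compactness in $L^2$, because the small scales could be confined to sets of vanishing area. The amplitude $\eps$ may be very small. We also do not know whether alternative (i) in Theorem \ref{thm:generic} can be dropped.
\end{remark}

\subsection{Notation and conventions}
\begin{itemize}
\item $C$ is an absolute constant unless other dependences are indicated.
\item $B_r$ is the open disc of radius $r$ centered at the origin, and $|E|$ is the area of $E$.
\item $\langle f\rangle_E=|E|^{-1}\int_Ef$, and $\Arg$ is the principal argument.
\item We often use the rearrangement bound
\begin{align}\label{eq:bathtub}
\int_E\frac{\dd x}{|x-y|}\le C|E|^{1/2},\qquad \forall y\in\C.
\end{align}
\end{itemize}

\section{Lyapunov functionals for perturbed circular flows}\label{sec:kin}
This section is purely kinematic. Let $X_t$, $t\in[0,T]$, be a jointly continuous family of area-preserving homeomorphisms of $\C$, and suppose that $X_t(o)=0$ for some fixed $o\in\C$. We assume that all other trajectories are $C^1$ and solve
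\begin{align}\label{eq:X}
\dot x=i\Omega(x)\,x+v(t,x),\qquad \Omega(x)=\frac{\gamma}{\delta^2+|x|^2}.
\end{align}
Here $\gamma>0$, $\delta\in\{0,1\}$, and $v$ is bounded, and continuous for $x\neq0$. Thus
\begin{align*}
\frac{\dot x}{x}=q(x):=i\Omega(x)+\frac{v(t,x)}{x}.
\end{align*}
We measure the perturbation $v$ by
\begin{align}\label{eq:e}
e(t,p)=|p|\,|v(t,p)|+\int_{B_{3|p|}}\Big(\frac1{|x|}+\frac1{|x-p|}\Big)|v(t,x)|\,\dd x.
\end{align}
Since $|p|\le|x|+|x-p|$, it follows from \eqref{eq:bathtub} that
\begin{align}\label{eq:err}
\int_{B_{3|p|}}\frac{|p|}{|x-p|}\Big(\frac{|v(t,x)|}{|x|}+\frac{|v(t,p)|}{|p|}\Big)\dd x\le Ce(t,p).
\end{align}

We fix an island with $o\in K\setminus U$, and write $P_t=X_t(P)$, and likewise for the other sets. Given $d\in(0,1]$ and $L>0$, we say that the island is \emph{$(d,L)$-separated} at time $t$ if
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} the open $d$-neighborhood of $P_t$ lies in $U_t$;
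\item\label{S2} the open $d$-neighborhood $N_t$ of $\de K_t$ lies in $D_t$, and $\int_{N_t}(1+|x|)\,\dd x\le L$.
\end{enumerate}

\begin{proposition}\label{prop:main}
Suppose that the island is $(d,L)$-separated at times $0$ and $T$, and that
\begin{align*}
\frac1T\int_0^T\langle e(t,\cdot)\rangle_{P_t}\,\dd t\le A.
\end{align*}
Then, for an absolute constant $C_*$,
\begin{align}\label{eq:main}
\gamma\log\frac{|P|}{\delta^2+|D\setminus P|}\le C_*(\gamma+A)+C_*\frac{|D|^{3/2}+|D|+L}{d\,T}.
\end{align}
\end{proposition}

No smallness of $A$ is required. We first record how separation produces short paths.

\begin{lemma}\label{lem:path}
Let $\Sigma\subset\C$ be compact and connected, let $0<d\le1$, and let $N$ be the open $d$-neighborhood of $\Sigma$. Any two points of $\Sigma$ are joined by a polygonal path $\sigma$ that stays within distance $d/2$ of $\Sigma$ and satisfies
\begin{align*}
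\int_\sigma h\,|\dd z|\le\frac{16}{d}\int_Nh\,\dd x
\end{align*}
for every measurable $h\ge0$ such that $h(z)\le2h(z')$ whenever $|z-z'|\le d$.
\end{lemma}

\begin{proof}
Consider the closed squares of a grid of mesh $d/4$ that meet $\Sigma$. Each has diameter less than $d/2$, and their union is connected. Hence the two points are linked by a chain of distinct such squares in which consecutive squares intersect. Let $\sigma$ cross each square $Q$ of the chain by one segment. That segment contributes at most $\frac d2\cdot2\inf_Qh\le\frac{16}{d}\int_Qh$. Summing over the chain gives the claim.
\end{proof}

\subsection{Linking on the double cover}
The set $U$ is simply connected and does not contain $o$. Hence $X_t(a)$ has a continuous logarithm $\lambda(t,a)$ on $[0,T]\times U$. For $a,b\in U$ we set
\begin{align*}
x=X_t(a),\qquad y=X_t(b),\qquad w=\lambda(t,a)-\lambda(t,b),\qquad \xi=\exp(w/2),
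\end{align*}
so that $\xi^2=x/y$.

The function $\cosh(w/4)$ never vanishes. Indeed, a zero would mean $\xi=-1$, hence $x=y$, hence $a=b$ and $\xi=1$. Since $[0,T]\times U\times U$ is simply connected, there is a continuous branch
\begin{align*}
F(t,a,b)=\arg\cosh(w/4),\qquad F(t,a,a)=0,
\end{align*}
and it is symmetric in $a$ and $b$. Up to the rotation of the two particles around the origin, $F$ records the winding of $\sqrt x$ around $-\sqrt y$. These two points lie in different lifts of the island to the double cover. We define
\begin{align*}
\mathcal F(t)=\frac1{|P|}\int_P\int_PF(t,a,b)\,\dd a\,\dd b.
\end{align*}

\begin{lemma}\label{lem:F}
For $t\in[0,T]$,
\begin{align}\label{eq:Fdot}
\mathcal F'(t)\le-\frac1{12|P|}\int_{P_t}\int_{P_t\cap B_{|y|/2}}\Omega(x)\,\dd x\,\dd y+C\gamma+C\langle e(t,\cdot)\rangle_{P_t}.
\end{align}
If \ref{S1} holds at time $t$, then $|\mathcal F(t)|\le C|D|^{3/2}/d$.
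\end{lemma}

\begin{proof}
Let $\tau=\tanh(w/4)=(\xi-1)/(\xi+1)$. Then
\begin{align}\label{eq:tau}
\Re\tau=\frac{|\xi|^2-1}{|\xi+1|^2},\qquad|\tau|=\frac{|\xi-1|^2}{|\xi^2-1|}\le\frac{2(|x|+|y|)}{|x-y|}.
\end{align}
Since $\dot w=q(x)-q(y)$, we have
\begin{align}\label{eq:Ft}
\de_tF=\frac14\big(\Omega(x)-\Omega(y)\big)\Re\tau+\frac14\Im\Big[\tau\Big(\frac{v(t,x)}{x}-\frac{v(t,y)}{y}\Big)\Big].
\end{align}
This is bounded on the compact set $[0,T]\times P\times P$, so we may differentiate under the integral. By symmetry, $\mathcal F'$ is $2/|P|$ times the integral of \eqref{eq:Ft} over $\{x,y\in P_t:\ |x|\le|y|\}$.

On this set $\Omega(x)\ge\Omega(y)$ and $|\xi|\le1$. Therefore
\begin{align*}
\Re\tau\le-\frac{1-|\xi|}{1+|\xi|}\le0,
\end{align*}
and the first term in \eqref{eq:Ft} is nonpositive. If $|x|\le|y|/2$, then $|\xi|\le2^{-1/2}$ and $\Re\tau\le-1/6$. Moreover,
\begin{align}\label{eq:Omy}
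\int_{B_{|y|/2}}\Omega(y)\,\dd x\le\gamma.
\end{align}
For the second term in \eqref{eq:Ft} we use $|\tau|\le4|y|/|x-y|$ and \eqref{eq:err} with $p=y$. This proves \eqref{eq:Fdot}.

Now assume \ref{S1}, and fix $y\in P_t$. As a function of $x\in U_t$, $F$ is the imaginary part of a holomorphic function with derivative $\tau/(4x)$.

The disc of radius $d$ around $y$ lies in $U_t$, so it does not contain the origin. On this disc $w$ is therefore the principal logarithm of $x/y$, which gives $\Re\xi>0$ and $|\tau|\le1$. Outside the disc, \eqref{eq:tau} gives
\begin{align*}
\frac{|\tau|}{|x|}\le\frac4{|x-y|}+\frac2{|x|}.
\end{align*}
Points within distance $d/2$ of $P_t$ satisfy $|x|\ge d/2$. At such points we conclude that
\begin{align*}
|\nabla_xF|\le Ch(x),\qquad h(x)=\frac1{d+|x|}+\frac1{d+|x-y|}.
\end{align*}
We join $y$ to any other point of $P_t$ using Lemma \ref{lem:path} with $\Sigma=P_t$. Since $F$ vanishes at $x=y$, \eqref{eq:bathtub} yields
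\begin{align*}
|F|\le\frac Cd\int_{U_t}h\,\dd x\le\frac{C|U|^{1/2}}{d}\qquad\text{on }P\times P.
\end{align*}
Hence $|\mathcal F(t)|\le C|P||U|^{1/2}/d\le C|D|^{3/2}/d$.
\end{proof}

\subsection{The truncated action}
For $a\notin D$ and $b\in P$ we now write
\begin{align*}
x=X_t(a),\qquad p=X_t(b),\qquad\zeta=x/p.
\end{align*}
Let $\Theta(t,a,b)$ be the increment of $\arg(x-z)$ as $z$ runs from $0$ to $p$ along a path in $D_t$. It does not depend on the path, since $D_t$ is simply connected and $x\notin D_t$. Taking the image under $X_t$ of a fixed path shows that $\Theta$ is a branch of $\arg(1-1/\zeta)$ that is continuous in time.

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. We define
\begin{align*}
G(t,a,b)=\Theta-\chi(|\zeta|)\,\Arg(1-1/\zeta).
\end{align*}

\begin{lemma}\label{lem:G}
For $b\in P$ and $t\in[0,T]$,
\begin{align}\label{eq:Gdot}
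\int_{\C\setminus D}\de_tG\,\dd a\le-\frac23\int_{B_{|p|/2}\setminus D_t}\Omega(x)\,\dd x+C\gamma+Ce(t,p).
\end{align}
If \ref{S2} holds at time $t$, then $G(t,\cdot,b)$ is integrable on $\C\setminus D$ and
\begin{align}\label{eq:Gbound}
\Big|\int_{\C\setminus D}G\,\dd a\Big|\le\pi|D|+\frac{CL}{d}.
\end{align}
\end{lemma}

\begin{proof}
Since $\dot\zeta=\zeta\,(q(x)-q(p))$, we have
\begin{align*}
\de_t\Theta=\Im\frac{q(x)-q(p)}{\zeta-1}.
\end{align*}
If $|\zeta|>3$, then $G\in2\pi\Z$ and $\de_tG=0$.

If $\frac12\le|\zeta|\le3$, then
\begin{align*}
|\de_tG|\le C\frac{|p|}{|x-p|}\,|q(x)-q(p)|,\qquad\Omega(x)+\Omega(p)\le\frac{5\gamma}{|p|^2}.
\end{align*}
By \eqref{eq:bathtub} and \eqref{eq:err}, this region contributes at most $C\gamma+Ce(t,p)$.

If $|\zeta|<\frac12$, then $G=\Theta$, and the part of $\de_tG$ coming from $\Omega$ is
\begin{align*}
-\big(\Omega(x)-\Omega(p)\big)\,\Re\frac1{1-\zeta}\le-\frac23\big(\Omega(x)-\Omega(p)\big).
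\end{align*}
The term with $\Omega(p)$ is handled by \eqref{eq:Omy}, and the part coming from $v$ by \eqref{eq:err}. This proves \eqref{eq:Gdot}.

Now assume \ref{S2}. Both $0$ and $p$ lie in $K_t$, and we choose a path between them as follows. If the segment $[0,p]$ does not meet $\de K_t$, it lies in $K_t$ and we use it. Otherwise, let $z_1$ and $z_2$ be its first and last points on $\de K_t$. We follow $[0,z_1]$, then the path $\sigma$ from $z_1$ to $z_2$ given by Lemma \ref{lem:path} with $\Sigma=\de K_t$, and then $[z_2,p]$. In both cases the path lies in $D_t$.

Close the path by the segment $[p,0]$, and let $n(x)$ be the winding number of the resulting loop around $x$. The increment of $\arg(x-z)$ along $[0,p]$ is $\Arg(1-1/\zeta)$. Hence, for almost every $x\notin D_t$,
\begin{align}\label{eq:Gsplit}
G=\big(1-\chi(|\zeta|)\big)\Arg(1-1/\zeta)+2\pi n(x).
\end{align}

As a function of $x\in\C$, the first term in \eqref{eq:Gsplit} is compactly supported, bounded by $\pi$, and odd under $\zeta\mapsto\bar\zeta$. Its integral over $\C$ vanishes, so its integral over $\C\setminus D_t$ is at most $\pi|D|$ in modulus.

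In the first case $n=0$. In the second case $n$ is, almost everywhere, a signed sum of the indicator functions of the triangles spanned by the origin and the edges of $\sigma$. By Lemma \ref{lem:path} with $h=1+|z|$,
\begin{align*}
\int|n|\,\dd x\le\frac12\int_\sigma|z|\,|\dd z|\le\frac{8L}{d}.
\end{align*}
This proves \eqref{eq:Gbound}.
\end{proof}

\subsection{The filamentation estimate}
\begin{proof}[Proof of Proposition \ref{prop:main}]
We integrate \eqref{eq:Fdot} and \eqref{eq:Gdot} over $[0,T]$, and average the latter over $b\in P$. Fubini's theorem applies because $\de_tG$ is bounded and, at each time, vanishes outside a set of labels of uniformly bounded area.

Let $E_t=D_t\setminus P_t$. The complement of $E_t$ is the union of $P_t$ and $\C\setminus D_t$. Adding suitable multiples of the two inequalities and using the bounds at times $0$ and $T$, we obtain
\begin{align}\label{eq:sum}
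\frac1{|P|}\int_0^T\!\!\int_{P_t}\int_{B_{|p|/2}\setminus E_t}\Omega(x)\,\dd x\,\dd p\,\dd t\le CT(\gamma+A)+C\frac{|D|^{3/2}+|D|+L}{d}.
\end{align}

Since $\Omega$ is radially decreasing, the inner integral is smallest when $E_t$ is replaced by a disc of the same area centered at the origin. Thus
\begin{align*}
\int_{B_{|p|/2}\setminus E_t}\Omega\,\dd x\ge\pi\gamma\log\frac{\delta^2+|p|^2/4}{\delta^2+|D\setminus P|/\pi}\ge\pi\gamma\log\frac{|p|^2/4}{\delta^2+|D\setminus P|}.
\end{align*}
If that disc contains $B_{|p|/2}$, the logarithms are nonpositive and the bound is trivial. By rearrangement again, the mean of $\log|p|^2$ over $P_t$ is at least $\log(|P|/\pi)-1$. Inserting these bounds in \eqref{eq:sum} and dividing by $T$ gives \eqref{eq:main}.
\end{proof}

\section{Application to the point vortex}\label{sec:pv}
The reflection $\omega(t,x)\mapsto-\omega(t,\bar x)$, $z\mapsto\bar z$, $\kappa\mapsto-\kappa$ maps solutions to solutions. We may therefore assume $\kappa>0$. The maps
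\begin{align*}
X_t=\Phi_t-z(t)
\end{align*}
fit the setting of Section \ref{sec:kin} with
\begin{align*}
o=z_0,\qquad\delta=0,\qquad\gamma=\frac{\kappa}{2\pi},\qquad v(t,x)=u(t,z+x)-u(t,z).
\end{align*}
Since $u$ is uniformly bounded, \eqref{eq:e} gives
\begin{align}\label{eq:epv}
e(t,p)\le C\|u\|_{L^\infty}|p|.
\end{align}

Let $c=\omega_0(z_0)$. Under the hypothesis of Theorem \ref{thm:pv}, a neighborhood of the given curve is foliated by nested level curves. They bound closed Jordan domains $K^s$, $|s|\le s_0$, which increase with $s$ and satisfy
\begin{align*}
z_0\in\de K^0,\qquad\omega_0=c\pm s\ \text{ on }\de K^s,\qquad\lim_{s\downarrow0}|K^s\setminus K^{-s}|=0.
\end{align*}
Here the sign is fixed. We choose $s_0$ so that $c_0:=|c\pm s_0|\neq0$.

\begin{lemma}\label{lem:pv}
Suppose that
\begin{align}\label{eq:loc}
J:=\sup_{t\ge0}\int_{K^{s_0}}|\Phi_t(a)-z(t)|\,\dd a<\infty.
\end{align}
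Then $d_\eps[\omega(t)]\le C'/t$ for some $\eps,C'>0$ and all large $t$.
\end{lemma}

\begin{proof}
For $0<\eps\le s_0/2$, consider the island
\begin{align*}
P=K^{-2\eps},\qquad U={\rm int}\,K^{-\eps},\qquad K=K^{\eps},\qquad D={\rm int}\,K^{2\eps}.
\end{align*}
Then $z_0\in K\setminus U$. The values of $\omega_0$ on $\de P$ and $\de U$ differ by $\eps$, and so do those on $\de K$ and $\de D$. Given $T>0$, the island is therefore $(d,L)$-separated at times $0$ and $T$ with
\begin{align*}
d=\min\big\{d_\eps[\omega_0],d_\eps[\omega(T)]\big\},\qquad L=|K^{s_0}|+J.
\end{align*}
By \eqref{eq:epv}, Proposition \ref{prop:main} applies with $A=C\|u\|_{L^\infty}J/|K^{-s_0}|$, which is independent of $\eps$ and $T$.

As $\eps\downarrow0$, the area $|P|$ stays bounded below while $|D\setminus P|\to0$. We fix $\eps$ so that the left-hand side of \eqref{eq:main} exceeds $C_*(\gamma+A)+1$. Then $d\le C'/T$ with $C'$ independent of $T$. For large $T$ we have $C'/T<d_\eps[\omega_0]$, and the claim follows.
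\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pv}]
Suppose, for a contradiction, that $\inf_td_\eps[\omega(t)]>0$ for every $\eps>0$. Let $d_*=\inf_td_{c_0/2}[\omega(t)]$.

On the open $d_*$-neighborhood of the curve $\Phi_t(\de K^{s_0})$ we have $|\omega(t)|>c_0/2$. This neighborhood thus has area at most $2\|\omega_0\|_{L^1}/c_0$. On the other hand, the $d_*$-neighborhood of a connected set has area at least $d_*$ times the diameter of the set. Hence the diameter of the curve is bounded uniformly in time.

The curve encloses $z(t)$, so \eqref{eq:loc} holds. Lemma \ref{lem:pv} then contradicts our assumption. This proves the first assertion.

If $\omega_0>0$ has finite second moment, conservation of $\kappa|z|^2+\int|x|^2\omega$ bounds $\int|x-z(t)|\,\omega(t,x)\,\dd x$ uniformly in time. Since $\min_{K^{s_0}}\omega_0>0$, this gives \eqref{eq:loc}. The second assertion follows from Lemma \ref{lem:pv}.
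\end{proof}

\section{Application to the far field}\label{sec:far}
For the Euler equations there is no point vortex to serve as the origin. We use a particle from the bulk of the vorticity instead. Passing to its frame by a translation would add a velocity that does not decay at infinity, so we localize the change of frame.

Throughout the next two subsections we work under the assumptions of Theorem \ref{thm:island}. By reflection we may assume $\Gamma>0$. We write $C_M$ for constants depending only on $M$. In particular, $\|u\|_{L^\infty}+\Gamma\le C_M$.

\subsection{Localized change of frame}
For every $t\in[0,T]$ we have $\int(1+|\Phi_t(a)|)|\omega_0(a)|\,\dd a\le M$. By \ref{H2}, $\int_{K\setminus U}|\omega_0|\ge1/(2M)$. Averaging over $K\setminus U$ with weight $|\omega_0|$, we find $o\in K\setminus U$ such that $\ell(t)=(1+|\Phi_t(o)|^2)^{1/2}$ satisfies
\begin{align}\label{eq:ell}
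\ell(0)+\ell(T)+\frac1T\int_0^T\ell(t)\,\dd t\le6M^2.
\end{align}

Fix $\chi_0\in C_c^\infty(B_4)$ with $\chi_0=1$ on $B_2$. For $|b|\le1$, take the linear stream function of the constant field $-b$ and multiply it by $\chi_0$. Let $H_b$ be the time-one map of the resulting divergence-free field. Then $H_b$ is an area-preserving diffeomorphism that depends smoothly on $b$, sends $b$ to $0$, and is the identity outside $B_4$. We set
\begin{align*}
g_t(x)=\ell(t)\,H_{\Phi_t(o)/\ell(t)}\big(x/\ell(t)\big),\qquad X_t=g_t\circ\Phi_t.
\end{align*}
The map $g_t$ preserves area, is bi-Lipschitz with an absolute constant $C_1\ge1$, and is the identity outside $B_{4\ell(t)}$. Moreover, $|\de_tg_t|\le C\|u\|_{L^\infty}$.

Hence $X_t(o)=0$, and the velocity field of $X_t$ is continuous, bounded by $C_M$, and equal to $u$ outside $B_{4\ell(t)}$. We write this field in the form \eqref{eq:X} with $\delta=1$ and $\gamma=\Gamma/(2\pi)$.

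\begin{lemma}\label{lem:efar}
If $|P|\ge1$, then $\langle e(t,\cdot)\rangle_{P_t}\le C_M\,\ell(t)$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
We omit the time variable. For $|x|\ge1$,
\begin{align*}
u(x)-\frac{i\gamma}{\bar x}=\frac{i}{2\pi\bar x}\int\frac{\bar y\,\omega(y)}{\bar x-\bar y}\,\dd y,\qquad\Big|\frac{i\gamma}{\bar x}-i\Omega(x)x\Big|\le\frac{\gamma}{|x|^2}.
\end{align*}
Let $\mu$ be the sum of the measure $|y||\omega(y)|\,\dd y$ and a point mass $\gamma$ at the origin. Its total mass is at most $2M$. Then
\begin{align}\label{eq:vbound}
|v(x)|\le C_M\mathbf 1_{|x|\le4\ell}+\mathbf 1_{|x|\ge1}\frac{f(x)}{|x|},\qquad f(x)=\int\frac{\dd\mu(y)}{|x-y|}.
\end{align}
By \eqref{eq:bathtub}, the first term in \eqref{eq:vbound} contributes at most $C_M\ell$ to $e(p)$.

The second term contributes at most $f(p)$ to $|p||v(p)|$. For the integral in \eqref{eq:e}, note first that
\begin{align}\label{eq:f1}
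\int_{|x|\ge1}\frac{f(x)}{|x|^2}\,\dd x\le2M\sup_y\int_{|x|\ge1}\frac{\dd x}{|x|^2|x-y|}\le CM.
\end{align}
This bounds the part with kernel $1/|x|$. It also bounds the part with kernel $1/|x-p|$ on $B_{|p|/2}$, where $|x-p|\ge|x|$.

On the remaining annulus we use
\begin{align*}
\frac1{|x-p||x-y|}\le\frac1{|p-y|}\Big(\frac1{|x-p|}+\frac1{|x-y|}\Big)
\end{align*}
together with \eqref{eq:bathtub} to obtain
\begin{align*}
\int_{|p|/2\le|x|\le3|p|}\frac{f(x)}{|x||x-p|}\,\dd x\le\frac2{|p|}\int\frac{C|p|}{|p-y|}\,\dd\mu(y)\le Cf(p).
\end{align*}
Altogether, $e(p)\le C_M\ell+Cf(p)$. Finally, \eqref{eq:bathtub} gives $\langle f\rangle_{P_t}\le CM|P|^{-1/2}\le CM$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:island}}
Let
\begin{align*}
d=C_1^{-1}\min\big\{d_\eps[\omega_0],d_\eps[\omega(T)]\big\},\qquad t\in\{0,T\}.
\end{align*}
By \ref{H1}, we have $|\omega(t)|>\eps$ on the open $C_1d$-neighborhood of $\Phi_t(\de P\cup\de K)$. This neighborhood therefore does not meet $\Phi_t(\de U\cup\de D)$. Applying $g_t$, we obtain \ref{S1} and the inclusion in \ref{S2}.

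We also obtain $N_t\subset g_t(\{|\omega(t)|>\eps\})$. Since $|g_t(x)|\le|x|+4\ell(t)$, it follows from \eqref{eq:ell} that
\begin{align*}
\int_{N_t}(1+|x|)\,\dd x\le\frac1\eps\int\big(1+|x|+4\ell(t)\big)|\omega(t,x)|\,\dd x\le\frac{C_M}{\eps}.
\end{align*}
Thus the island is $(d,C_M/\eps)$-separated at times $0$ and $T$.

The ratio is at least $1$, so $|P|\ge1$. By Lemma \ref{lem:efar} and \eqref{eq:ell}, Proposition \ref{prop:main} applies with $A=C_M$. Since $1/(2\pi M)\le\gamma\le M$, we can choose $\Lambda(M)\ge1$, depending only on $M$, such that
\begin{align*}
\gamma\log\Lambda(M)\ge C_*(\gamma+A)+1.
\end{align*}
If the ratio is at least $\Lambda(M)$, then \eqref{eq:main} gives
\begin{align*}
d\,T\le C_*\big(|D|^{3/2}+|D|+C_M/\eps\big),
\end{align*}
which is the desired estimate.\qed

\subsection{Genericity}
It remains to show that islands of large ratio are abundant.

\begin{lemma}\label{lem:dense}
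Let $0\not\equiv\omega_0\in C_c^\infty$ and $\Lambda\ge1$. There are an island of ratio greater than $\Lambda$ and a function $0\le\varphi\in C_c^\infty$ such that, for all small $\eta>0$, the function $\omega_0+\eta\varphi$ carries the island at amplitude $\eta/3$.
\end{lemma}

\begin{proof}
Let $\omega_0$ be supported in $B_\rho$. For large $R$ and $s=1/R$, set $K=\overline{B_R}$, $D=B_{R+s}$, and
\begin{align*}
U&=\{\rho+1<|x|<R-s\}\setminus\{\Re x>0,\ |\Im x|\le s\},\\
P&=\{\rho+1+s\le|x|\le R-2s\}\setminus\{\Re x>0,\ |\Im x|<2s\}.
\end{align*}
Then $|D\setminus P|\le C(1+\rho)^2$, while $|P|\to\infty$ as $R\to\infty$. Hence the ratio exceeds $\Lambda$ for large $R$.

Choose $\varphi\ge0$ equal to $1$ on $\de P\cup\de K$ and to $0$ on $\de U\cup\de D$. Then \ref{H1} holds with $\eps=\eta/3$. Since $B_\rho\subset K\setminus U$, condition \ref{H2} holds for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
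Let $Y$ be $\X$ or any other space as in the statement. Let $\mathcal O_n\subset Y$ be the set of data with $\Gamma\neq0$ that carry, at some amplitude, an island of ratio greater than $n$. This set is open, because $Y$ embeds continuously in $\X$. It is dense by Lemma \ref{lem:dense} and the density of $C_c^\infty$. By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set.

Let $\omega_0$ belong to this set, and suppose that (i) fails. Then there are points $c(t)$ such that $\int|x-c(t)||\omega(t,x)|\,\dd x$ is bounded. By the conservation laws,
\begin{align*}
|\Gamma||c(t)|\le\Big|\int x\,\omega_0\,\dd x\Big|+\int|x-c(t)||\omega(t,x)|\,\dd x,
\end{align*}
so $c(t)$ is bounded as well. Hence there is $M\ge\max\{1,1/|\Gamma|\}$ with $\|\omega(t)\|_\X\le M$ for all $t\ge0$.

The datum $\omega_0$ carries an island of ratio greater than $\Lambda(M)$, at some amplitude $\eps$. Since $d_\eps[\omega_0]>0$, Theorem \ref{thm:island} gives (ii).

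Finally, an orbit that is precompact in $\X$ modulo translations is bounded in $\X$ after translation, which excludes (i). It is also uniformly equicontinuous, which excludes (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
For $\omega_0\in\X_+$, conservation of the second moment and the Cauchy--Schwarz inequality give
\begin{align*}
\|\omega(t)\|_\X\le m(\omega_0):=\|\omega_0\|_{L^\infty}+\Gamma+\Big(\Gamma\int|x|^2\omega_0\,\dd x\Big)^{1/2},\qquad\forall t\ge0.
\end{align*}
The function $m$ is continuous on $\X_+$. Let $\mathcal O$ be the set of $\omega_0\in\X_+$ for which there is $M\ge1$ such that $m(\omega_0)<M$, $\Gamma>1/M$, and $\omega_0$ carries an island of ratio at least $\Lambda(M)$. This set is open.

To see that it is dense, take a nonzero, nonnegative $\omega_0\in C_c^\infty$. Fix $M\ge1$ with $m(\omega_0)<M$ and $\Gamma>1/M$, and apply Lemma \ref{lem:dense} with $\Lambda=\Lambda(M)$. For all small $\eta>0$ we have $\omega_0+\eta\varphi\in\mathcal O$.

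Now let $\omega_0\in\mathcal O$, with its constant $M$, its island and its amplitude $\eps$. Choose a neighborhood $\mathcal V$ of $\omega_0$ on which the same conditions hold and on which $\|f-\omega_0\|_{L^\infty}<\eps/4$. Then
\begin{align*}
d_\eps[f]\ge d_0:=d_{\eps/2}[\omega_0]>0,\qquad\forall f\in\mathcal V.
\end{align*}
Let $C'=C(M,\eps,|D|)$ be the constant of Theorem \ref{thm:island}, and set $T_0=2C'/d_0$. For every solution starting in $\mathcal V$ and every $t\ge T_0$, that theorem gives
\begin{align*}
d_\eps[\omega(t)]\le\frac{C'}{t}<d_0.
\end{align*}
In particular, $\omega(t)\notin\mathcal V$.
\end{proof}

\end{document}
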